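\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{order_thm}{Well-Ordering Theorem~\ref{order_theorem}}
\newtheorem*{limit_thm}{Convergence Theorem~\ref{limit_theorem}}
\newtheorem*{component_thm}{Component Theorem~\ref{component_theorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\FF{\mathcal F}
\def\EE{\mathcal E}
\def\HH{\mathcal H}
\def\cl{\textnormal{cl}}
\def\scl{\textnormal{scl}}
\def\fil{\textnormal{fill}}
\def\area{\textnormal{area}}
\def\wt{\textnormal{wt}}
\def\rem{\textnormal{rem}}

\begin{document}

\title[The scl spectrum of a free group is well-ordered]{The values of stable commutator length on a free group are well-ordered}
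\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable commutator length on a free group is rational, and computer experiments suggest that its values fill out whole intervals of $\Q$. We show that, on the contrary, the set of values on integral chains is {\em well-ordered}. There is a gap above every value, in particular above $1/2$, and the set of values is nowhere dense. This disproves the interval conjecture of Calegari--Walker.

The main step is to show that whenever the stable commutator lengths of a sequence of words converge, the limit is the stable commutator length of an element of a {\em limit group} which maps to infinitely many of the words. It also follows that $\cl(g^N)/N$ approximates $\scl(g)$ uniformly over all $g$ with bounded $\scl$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The spectrum}

Let $F$ be a nonabelian free group of finite rank. For $g\in[F,F]$, let $\cl(g)$ be the word length of $g$ with respect to the set of all commutators, and let $\scl(g)=\lim\cl(g^N)/N$. The function $\scl$ extends to a norm on the space $B_1^H(F)$ of homogeneous $1$-boundaries; see \cite{Cal_scl}. By the {\em spectrum} we mean its set of values on integral chains. This contains the set of values on elements. By the Random Isometry Theorem of Calegari--Walker \cite{CW}, it does not depend on the rank.

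The spectrum consists of rational numbers \cite{Cal_rational}, and the least positive value on an element is $1/2$ \cite{DH}. Every class in $\Q/\Z$ is represented, and there is a subset of order type $\omega^\omega$ \cite{Cal_sails,CW}. In experiments the values look sparse near $1/2$ and dense further up. Calegari asked whether the values on elements are dense in some interval, and whether they include all large rational numbers (\cite{Kourovka}, Problem~18.41). The {\em interval conjecture} of \cite{CW} asserts that the spectrum contains $\Q\cap[3/4,1]$. In the other direction, it was not known whether $1/2$ is isolated among the values on elements.

Our main result settles all of these questions.

\begin{order_thm}
The set of values of $\scl$ on integral chains in $B_1^H(F)$ is a well-ordered subset of $\R$.
\end{order_thm}

So for every real $r$ there is an $\epsilon>0$ such that no value lies in $(r,r+\epsilon)$. In particular there is a {\em second gap} above $1/2$. The spectrum is nowhere dense, both of Calegari's questions have negative answers, and the interval conjecture is false.

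Calegari \cite{Cal_sails} compared the increasing sequences in the spectrum with volumes of Dehn fillings. The theorem completes this comparison: it is the counterpart of the J{\o}rgensen--Thurston theorem that volumes of hyperbolic $3$-manifolds are well-ordered.

\subsection{Limits of chains}

A sequence of words $x_n$ in $F$ defines an element $x$ of an ultrapower $G$ of $F$. Every finitely generated subgroup of $G$ is a limit group, and if it contains $x$, it admits homomorphisms to $F$ taking $x$ to $x_n$ for almost all $n$.

\begin{limit_thm}
For every chain $x$ in $G$ there is a finitely generated subgroup $L<G$ with $\scl_L(x)=\lim\scl_F(x_n)$.
\end{limit_thm}

Homomorphisms do not increase $\scl$, so the limit cannot be approached from above. Convergence results were previously known for surgery families, in which the shape of the word is fixed and only exponents vary \cite{Cal_sails,Chen}. Here the sequence is arbitrary.

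The Convergence Theorem concerns sequences of chains with a bounded number of terms. The next result removes this restriction.

\begin{component_thm}
For every $B$ there is a $k$ such that every integral chain with $\scl\le B$ is equal in $B_1^H(F)$ to a sum of at most $k$ elements of $F$.
\end{component_thm}

\subsection{The argument and its sources}

The Convergence Theorem has two halves. In \S~\ref{finite_section} we show that $\scl_G(x)$ is already achieved in a finitely generated subgroup. This rests on $L^2$-homology, in particular on theorems of Jaikin-Zapirain \cite{Jaikin} and Kielak \cite{Kielak}, and on the towers of Kharlampovich--Myasnikov and Sela.

The other half is the equality $\scl_G(x)=\lim\scl_F(x_n)$. The difficulty is that efficient surfaces for $x_n$ can have unbounded degree, so they do not define a surface in $G$. We replace them by surfaces in $G$ one scale at a time. In \S~\ref{cutting_section} we make one such step, and in \S~\ref{rounding_section} we pass to the limit of infinitely many steps. The scales are not well-ordered, and in \S~\ref{limit_section} we use \S~\ref{finite_section} a second time to complete the induction. The Component and Well-Ordering Theorems are proved in \S~\ref{order_section}.

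The plan of proving well-ordering by passing to a limit group is that of Fujiwara--Sela \cite{FS}, who used it for growth rates. Our markers are modelled on those of symbolic dynamics, and Lemma~\ref{lifting_lemma} on the canonical representatives of Rips--Sela \cite{RS}. Lemma~\ref{bridge_lemma} is in the spirit of Mineyev's essential edges \cite{Mineyev}. The minimization in Proposition~\ref{finite_proposition} imitates Hrushovski's predimensions. The forest in \S~\ref{rounding_section} plays the role that independent generators \cite{Gaboriau} play in the Rips machine.

\section{Long and short words}\label{words_section}

\subsection{Chains and surfaces}

A {\em chain} in a torsion-free group $H$ is a finite rational combination of elements, subject to $g^{-1}=-g$. We write $|x|_1$ for its $\ell^1$ norm, and set $\scl_H(x)=\infty$ if $x$ is not null-homologous. For a compact oriented surface put $\area(S)=-\chi^-(S)$. Then $\scl_H(x)$ is the infimum of $\area(S)/2N$ over monotone admissible surfaces of degree $N$ (\cite{Cal_scl}, \S~2.6).

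A {\em triangle} is a bar simplex $(g,h)$ with $g,h,gh\ne1$. Its boundary is $g+h-gh$. A {\em $2$-chain} is a finite rational combination of triangles, and $\fil(x)$ is the infimum of $|c|_1$ over $2$-chains with $\partial c=x$. Triangulating admissible surfaces gives
\begin{equation}\label{fill_equation}
2\,\scl(x)\le\fil(x)\le4\,\scl(x)+|x|_1.
\end{equation}
To {\em dilute} a chain is to replace each term $g$ by $\frac1k g^k$ for large $k$. This moves the chain a distance $0$ for $\scl$, and makes $|x|_1$ as small as we like.

In a free group, the sides $g,h,(gh)^{-1}$ of a triangle are reduced products $p_1^{-1}p_2$, $p_2^{-1}p_3$, $p_3^{-1}p_1$. We call the $p_i$ the {\em legs}, and think of them as issuing from the {\em centre} of a tripod.

\subsection{The ultrapower}

Fix a nonprincipal ultrafilter on $\N$. Limits in $n$, and the phrase ``almost all $n$'', refer to it. A star denotes an ultrapower, and $G=F^*$. An object is {\em internal} if it is an ultraproduct of ordinary objects. Elements of $G$ are reduced words with length in $\N^*$, and combinatorial arguments apply to internal objects coordinate by coordinate. ``Finite'' always has its ordinary meaning, and elements of $\Z^*\setminus\Z$ are called infinite. An {\em internal chain} is a sequence of chains in $F$, with no bound on the number of terms.

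A finitely generated $L<G$ is a limit group, hence finitely presented \cite{KM,Sela}. So taking $n$th coordinates of generators defines homomorphisms $\pi_n:L\to F$ for almost all $n$. For chains in $G$ we write
$$d(x,x')=\scl_G(x-x'),\qquad s(x)=\lim\scl_F(x_n).$$
The second definition makes sense for internal chains too. Clearly $s\le\scl_G$.

We use the Fine--Wilf theorem: a word of length at least $i+j$ with periods $i$ and $j$ has period $\gcd(i,j)$. A cyclically reduced word is {\em primitive} if it is not a proper power. Call $u$ {\em aperiodic} if its least period is at least $|u|/20$. In that case a letter of any word lies in at most $20$ occurrences of $u$, and if $u$ occurs in a power of a cyclically reduced word $g$, it occurs in $g^{21}$. If $a$ is primitive, then $a^k$ is aperiodic for $2\le k\le20$. So is $py$, whenever $p$ is a prefix of $a^\infty$ extending $a^2$ and the letter $y$ breaks the period.

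A word {\em avoids} a set $W$ if it has no subword in $W^{\pm1}$. A chain, possibly internal, {\em avoids} $W$ if its terms are cyclically reduced and all their powers avoid $W$.

\subsection{Full subgroups}

\begin{definition}
A subgroup $K$ with $F\le K\le G$ is {\em full} if it is closed under taking subwords, and under taking powers with exponents in $\Z^*$. Words in $K$ are called {\em short}, and all other words {\em long}. We say $K$ is {\em divisible} if every long word is a concatenation of two long words.
\end{definition}

Two long words have the same {\em germ} if their common prefix is long. Left multiplication induces an action of $K$ on germs.

\begin{lemma}\label{germ_lemma}
A full subgroup $K$ acts freely on germs. If $w$ is long, then $(k,k')\mapsto kwk'$ is injective on $K\times K$, and $w^{-1}\notin KwK$.
\end{lemma}
\begin{proof}
Suppose $k\ne1$ fixes the germ of $w$. Then in the Cayley tree the paths $[1,w]$ and $k[1,w]$ share a long segment with the same orientation. This segment lies on the axis of $k$, so it is a subword of a power of $k$, which is absurd. Right multiplication by $K$ does not change germs, so the second claim follows. If $kwk'=w^{-1}$ then $(wk')^2\in K$. But $wk'$ is a product of subwords of its square.
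\end{proof}

Here is our main source of full subgroups. A {\em base} is an internal set $\HH_0$ of words which contains the letters and is closed under subwords and inverses. For $t\in\N^*$, let $\HH_{t+1}$ consist of all subwords of elements $uv$ and $u^m$, with $u,v\in\HH_t$ and $m\in\Z^*$. The {\em height} of a word is the least $t$ for which it lies in $\HH_t$. A {\em cut} is a nonempty initial segment $\tau\subset\N^*$ closed under adding $1$. The words with height in $\tau$ form a full subgroup $K_\tau$.

Each $K_\tau$ is divisible. Indeed, if $w$ has height $t+2$, its shortest prefix of height at least $t$ has height exactly $t$, and so the rest of $w$ has height greater than $t$.

\subsection{Markers}

A {\em marker system} is a finite set $U=U^{-1}$ of aperiodic words, none of which is a proper subword of another. Given a full subgroup, we say $U$ is {\em good} if its members are long, and no letter of any word lies in more than $80$ occurrences of markers.

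\begin{lemma}\label{marker_lemma}
Let $K$ be divisible, let $W$ be a finite set of long words, and let $m\in\N$. There is a good marker system, made of subwords of $W^{\pm1}$, such that each member of $W$ contains $m$ disjoint markers.
\end{lemma}
\begin{proof}
Cut each member of $W$ into $m$ long pieces. Choose as few long words as possible so that each piece contains one of them or its inverse. Up to inversion no two of them have a long subword in common, since it could replace both.

Every long word has a long aperiodic subword: either the word itself, or the square of its least period. Replace each chosen word by such a subword, and add inverses. An occurrence of a marker through a given letter is long on the left or on the right of that letter. Two occurrences which are long on the same side are of the same marker, up to inversion. So there are at most $2\cdot2\cdot20$ occurrences.
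\end{proof}

The endpoints of occurrences of markers in a word are its {\em marks}. They cut the word into {\em blocks}. Let $\sigma(g)$ be the sequence of blocks of $g$, regarded as a word in a new alphabet.

\begin{lemma}\label{tripod_lemma}
The legs of any triangle have prefixes $q_i$ such that
$$\sigma(p_i^{-1}p_j)=Y_i^{-1}\,b_{ij}\,Y_j,$$
where $b_{ij}$ is a finite sequence of blocks spelling $q_i^{-1}q_j$, and $Y_i$ depends only on $i$. Every mark interior to $q_i^{-1}q_j$ is at the centre or on a marker which crosses the centre in one of the three sides. If $U$ is good, $b_{ij}$ has length $O(1)$.
\end{lemma}
\begin{proof}
Consider the occurrences of markers which cross the centre in one of the sides, and let $z_i$ be the farthest point of $p_i$ which they reach (the centre, if there are none). Let $q_i$ end at the first mark of the word $p_i$ which is not before $z_i$, or at the end of $p_i$ if there is no such mark. Beyond $q_i$, both sides containing $p_i$ have the same marks. A marker with an endpoint inside another marker contains one of its end letters. This bounds the number of marks up to $z_i$.
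\end{proof}

Here and below, implied constants are absolute unless we say otherwise.

\subsection{Towers}

A {\em tower} over a group $P$ is the last term of a finite sequence $P=T_0<T_1<\cdots$, where $T_j$ retracts to $T_{j-1}$ and is obtained from it by one of these operations:
\begin{enumerate}
\item taking the free product with $\Z^k$ or with the group of a closed aspherical surface;
\item forming $T_{j-1}*_A(A\times\Z^k)$, where $A$ is abelian and nontrivial;
\item attaching a compact connected surface along its boundary to nontrivial loops.
\end{enumerate}
We need the following theorem of Kharlampovich--Myasnikov \cite{KM} and Sela \cite{Sela}. Let $\tilde L$ be a finitely generated group containing a nonabelian free group $F'$ of finite rank. Then there are finitely many homomorphisms from $\tilde L$ to towers over $F'$, each the identity on $F'$, such that every retraction $\tilde L\to F'$ factors through one of them.

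\begin{lemma}\label{lifting_lemma}
Let $K$ be full or trivial, and let $L<G$ and $C<L\cap K$ be finitely generated.
\begin{enumerate}
\item There is a locally indicable tower $T$ over a group $P=C'*E$, where $C\le C'\le K$ and $E$ is a nontrivial free group, and there are homomorphisms $L\to T\to G$. The first is the identity on $C$, the second is the identity on $C'$, and their composite is the inclusion.
\item If $K$ is full, any finitely many nontrivial elements of $L$ survive under some homomorphism $L\to K$ which is the identity on $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $K$ is trivial, apply the theorem above to $\langle L,F\rangle$ and the maps $\pi_n$, and take $P=F$. So let $K$ be full. Choose a finite presentation of $L$ whose relations are triangles, and whose generators include generators of $C$.

We first build a system of {\em short} markers. Consider the long legs of the triangles in turn. If no short prefix of the leg contains a marker yet, add a short aperiodic prefix and its inverse, choosing the prefix so that it does not occur in any earlier marker, generator of $C$, or inverse of one. To find it, take the longest prefix which does so occur and add a letter. If the result is not aperiodic, extend it until its period breaks. Since $K$ is full, the prefix is still short.

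By Lemma~\ref{germ_lemma} there is a map $\rho$ from $G$ to the free product of $K$ with a free group, such that
$$\rho(1)=1,\qquad\rho(g^{-1})=\rho(g)^{-1},\qquad\rho(kgk')=k\rho(g)k'\quad(k,k'\in K).$$
Namely, choose one long word from each pair of mutually inverse double cosets, and send it to a new free generator. In Lemma~\ref{tripod_lemma}, the interior marks of $q_i^{-1}q_j$ are at a short distance from the centre. If $q_i$ or $q_j$ is long, it carries a mark at a short distance from the centre. So applying $\rho$ to each block of $b_{ij}$ and multiplying gives $\rho(q_i)^{-1}\rho(q_j)$.

Call a block {\em special} if it appears in some $b_{ij}$ or is a generator of $C$. Let $F'$ be the free product of $F$ with the free group on the special blocks. Spelling out all other blocks in $F$, we regard the $\sigma(g)$ and $Y_i$ as elements of $(F')^*$. Define $\eta:F'\to P=C'*E$ to be $\rho$ on special blocks, and the identity from $F$ to a free factor of $E$. Here $C'\supset F$ and $E$ are finitely generated, and $\eta$ kills each $b_{12}b_{23}b_{31}$. Evaluating blocks gives homomorphisms $(F')^*\to G$ and $P\to G$ which are compatible with $\eta$. The first takes $\sigma(g)$ to $g$.

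For almost all $n$, the assignment $g\mapsto\eta(\sigma(g)_n)$ on generators therefore defines a homomorphism $L\to P$. It is the identity on $C$, and $\pi_n$ factors through it, so any given nontrivial element survives for almost all $n$. Since $C'$ is a nonabelian limit group, the retractions $C'*E\to C'$ discriminate \cite{BMR}. This proves (2).

Let $\tilde L<(F')^*$ be generated by $F'$, the $\sigma(g)$ and the $Y_i$. Almost all of its coordinate maps factor through a single tower $\tilde T$ over $F'$, so its inclusion in $(F')^*$ does too. Push $\tilde T$ forward along $\eta$, one floor at a time. If a boundary curve of a surface becomes trivial, cap it with a disk; this changes the pushout only by splitting off free factors, which we retain as floors of type (1). Discard any resulting spheres or projective planes, which is harmless because $G$ and the previous floor are torsion-free. We obtain a tower $T$ over $P$, with a map to $G$. The assignment $g\mapsto\sigma(g)$ now respects the relations of $L$, and defines $L\to T$.

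The kernel of each retraction $T_j\to T_{j-1}$ is a free product of free, free abelian and aspherical surface groups. So $T$ is locally indicable.
\end{proof}

\begin{lemma}\label{splitting_lemma}
Let $K$ be full and let $L<G$ be finitely generated. There is a finite set $E\subset K$ such that
$$\langle L,K\rangle=\langle L,K'\rangle*_{K'}K$$
for every full subgroup $K'$ with $E\subset K'\subset K$.
\end{lemma}
\begin{proof}
The group $G$ is linear, hence equationally Noetherian \cite{BMR}. So the system of all equations over $K$ satisfied by the generators of $L$ is equivalent in $G$ to a finite subsystem. Let $E$ be the set of coefficients of this subsystem.

Suppose $m_1k_1\cdots m_rk_r=1$, with $m_i\in\langle L,K'\rangle\setminus K'$ and $k_i\in K\setminus K'$. We use ``long'' and ``germ'' with respect to $K'$. By Lemma~\ref{germ_lemma}, for each $i\ge2$ at most one $y_i\in K'$ takes the germ of $k_i$ to that of $k_{i-1}^{-1}$. Let $C<K'$ be generated by $E$, the $y_i$ and the coefficients of the $m_i$. Lemma~\ref{lifting_lemma} gives $h:\langle L,C\rangle\to K'$ fixing $C$, with $h(m_i)\ne y_i$.

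By the choice of $E$ we have $\prod h(m_i)k_i=1$. But each $h(m_i)k_i$ is long, and only a short word cancels between consecutive factors. This is a contradiction.
\end{proof}

\section{Finitely many generators suffice}\label{finite_section}

In this section we prove the following.

\begin{proposition}\label{finite_proposition}
Let $K$ be full or trivial, and let $x$ be a chain in $G$. There is a finitely generated $L<G$, containing the terms of $x$, such that
$$\scl_{\langle L,K\rangle}(x-x')=\scl_G(x-x')$$
for every chain $x'$ in $K$.
\end{proposition}

Enlarging a group can lower $\scl$ in two ways. It can lower the Gromov norm of a relative homology class, or it can create new classes. We control these in \S~\ref{extension_subsection} and \S~\ref{closed_subsection} respectively.

\subsection{Background}

For $H$ locally indicable, the Linnell ring $D(H)\supset\Q H$ is a division ring \cite{JL}, and $D(H')\subset D(H)$ for $H'<H$. We write $D$ for the ring of the ambient group; for $G$ it is the union over finitely generated subgroups. Nontrivial abelian subgroups are $D$-acyclic. If a finite connected graph or a compact connected oriented surface has nontrivial image in $H$, its homology with coefficients in $D$ lies in degree $1$ and has dimension $-\chi$. A subgroup $H'$ is {\em independent} in $H$ if $H_1(H',1;D)\to H_1(H,1;D)$ is injective. We use four theorems.
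\begin{itemize}
\item[(L1)] A finitely generated subgroup of a free group $H$ lies in a finitely generated independent subgroup with the same image in $H_1(H,1;D)$ (\cite{Jaikin}, Thm.~1.1 and its corollaries).
\item[(L2)] Let $H$ be free of finite positive rank. If a square matrix over $\Q H$ is invertible over $D(H)$, then there are a finite index subgroup $H'$ and a nonzero $\psi:H'\to\Z$ such that the induced matrix over $\Q H'$ is invertible over the Novikov ring of $\psi$ (\cite{Kielak}, Thm.~5.2).
\item[(L3)] If $H$ is a finitely generated subgroup of a limit group $M$, then $H_1(H;D)\to H_1(M';D)$ is injective for some $M'\supset H$ of finite index in $M$ (\cite{BK}, Cor.~28; \cite{FM}, Thm.~B). By Shapiro's lemma, $H_1(H;D(H))\to H_1(M;D(M))$ is injective.
\item[(L4)] A limit group has a free normal subgroup with torsion-free nilpotent quotient \cite{Kochloukova}.
\end{itemize}

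We also use standard facts about real bounded cohomology; see \cite{Cal_scl}, Ch.~2, and \cite{BBFIPP,Marchand}. Since circles are amenable, a class $b\in H^2_b(H)$ can be evaluated on any compact oriented surface $S$ mapping to $H$. This is additive under gluing, and $|\langle b,S\rangle|\le2\|b\|\area(S)$. Equality holds for some class of norm $1$ on $S$ itself, if $\chi(S)<0$. For a homogeneous quasimorphism $\phi$ we have $\langle[\delta\phi],S\rangle=\phi(\partial S)$, and Bavard duality reads
\begin{equation}\label{bavard_equation}
4\,\scl(x)=\sup\lbrace\phi(x):\|[\delta\phi]\|\le1\rbrace.
\end{equation}
Classes of norm at most $1$ on the factors of a free product extend to a class of norm at most $1$. If $H/N$ is amenable, restriction identifies $H^2_b(H)$ isometrically with the invariant classes in $H^2_b(N)$. Finally, $H^2_b$ is a dual Banach space. A class vanishes if it vanishes on all finitely generated subgroups, because a bounded primitive of a $2$-cocycle is unique and is bounded by the norm of the cocycle.

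\subsection{Extending bounded classes}\label{extension_subsection}

\begin{lemma}\label{bridge_lemma}
Let $V$ be a finitely generated independent subgroup of a finitely generated free group $H$. Every class in $H^2_b(V)$ extends to $H$ with the same norm.
\end{lemma}
\begin{proof}
Adjoin generators of $H$ to a basis of $V$, so as to get elements $v_1,\dots,v_r$ representing a basis of $H_1(H,1;D)$. They generate freely, since a cycle in their Cayley graph would be a linear relation. As $V$ is a retract of the group they generate, we may assume it is this group.

The Fox matrix $J$ of the $v_i$ is invertible over $D$. Take $H'$ and $\psi$ from (L2), and extend $\psi$ to a function on $H$ with $\psi(hg)=\psi(h)+\psi(g)$ for $h\in H'$. The {\em level} of an edge is the value of $\psi$ at its initial vertex. A Novikov chain is a $1$-chain with only finitely many edges above each level. Then $J$ is a bijection from Novikov chains of $v$-edges $(g,gv_i)$ to Novikov chains in the Cayley tree. Both $J$ and $J^{-1}$ raise levels by at most some constant $c$.

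Let $X_t$ be the graph with vertex set $H$, all $v$-edges, and the tree edges of level at most $t$. For a tree edge $e$, truncating $J^{-1}e$ gives a finite chain in $X_t$ with the same boundary as $e$. So $X_t$ is connected. In a cycle of $X_t$, the part made of $v$-edges is $-J^{-1}$ of the other part, so it has level at most $t+c$. Hence every $v$-edge of level greater than $t+c$ separates $X_t$.

Reading only these edges along a path from $1$ to $g$ therefore gives a well-defined element $\theta_t(g)\in V$. We have $\theta_t(gv)=\theta_t(g)v$ for $v\in V$ and $t$ sufficiently negative. Given an invariant bounded cocycle $b$ on $V^3$, put $b_t=\theta_t^*b$. Translation by $h\in H'$ takes $b_t$ to $b_{t+\psi(h)}$. So a Banach limit as $t\to-\infty$ is $H'$-invariant, and it restricts to a copy of $b$ on every coset $gV$. Now average over the cosets of $H'$.
\end{proof}

\begin{lemma}\label{extension_lemma}
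Let $L$ be a limit group, and let $Y\to Z\to X=K(L,1)$ be maps of complexes with finitely many components. Suppose each component of $Z$ is aspherical, with finitely generated fundamental group injecting into $L$. Suppose every class in $H_1(Y;D)$ which dies in $X$ already dies in $Z$. Then for every $b\in H^2_b(Z)$ there is $b'\in H^2_b(X)$ with $\|b'\|\le\|b\|$ and with the same pullback to $Y$.
\end{lemma}
\begin{proof}
Let $N$ be a free normal subgroup as in (L4), and let $\tilde Y\to\tilde Z\to\tilde X$ be the covers with deck group $L/N$. We claim that
$$H_1(\tilde Z;D(N))\to H_1(Z;D(L))$$
is injective. Let $M$ be the group of a component of $Z$, and $N_M=N\cap M$. Consider the crossed products $R=D(N)*(L/N)$ and $R_M=D(N_M)*(M/N_M)$ inside $D(L)$. By (L3) and a direct limit, $H_1(M;R_M)=H_1(N_M;D(N_M))$ injects into $H_1(M;D(M))$. The ring $R$ is free over $R_M$, so $H_1(M;R)$ injects into $R\otimes_{R_M}H_1(M;D(M))$. Finally $R\otimes_{R_M}D(M)\to D(L)$ is injective, because $D(M)$ is the Ore field of fractions of $R_M$. This proves the claim. Hence the hypothesis on kernels holds for the covers, with coefficients in $D(N)$.

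Let $Y_0\subset\tilde Y$ be a finite subcomplex. Replacing the components of $\tilde Z$ which it meets, and then $\tilde X$, by large finitely generated free factors, we get maps $Y_0\to Z_0\to X_0$ for which the hypothesis still holds. Join a new vertex $o$ by an edge to each component of $Y_0$, and attach the same edges to $Z_0$ and $X_0$. This gives connected spaces $Y^+\to Z^+\to X^+$, and the second map is an injection of free groups. A class in $H_1(Y^+,o;D)$ which dies in $X^+$ does not involve the new edges, so it dies in $Z^+$.

Apply (L1) to the image of $\pi_1Y^+$ in $\pi_1Z^+$. The resulting subgroup $V$ is independent in $\pi_1Z^+$, and by the last paragraph also in $\pi_1X^+$. Extend $b$ from $Z_0$ to the free product $\pi_1Z^+$, restrict to $V$, and extend by Lemma~\ref{bridge_lemma}. Restricting to $X_0$ and pulling back by a retraction, we get a class on $\tilde X$ of norm at most $\|b\|$ which agrees with $b$ on $Y_0$.

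By weak-$*$ compactness there is such a class which agrees with $b$ on all of $\tilde Y$. These classes form a compact convex set, in which the amenable group $L/N$ has a fixed point. The fixed point descends to the required $b'$.
\end{proof}

\subsection{Closed surfaces}\label{closed_subsection}

Let $K$ be full or trivial.

\begin{lemma}\label{injective_lemma}
The map $H_1(K)\to H_1(G)$ is injective with coefficients in $\Q$ or $D$.
\end{lemma}
\begin{proof}
Let $C<K$ be finitely generated. Choose a finitely generated $L\supset C$ so that $H_1(C)$ has the same kernel in $L$ as in $G$, and apply Lemma~\ref{lifting_lemma}. The map $H_1(C')\to H_1(T)$ is injective: for $\Q$ because $C'$ is a retract, and for $D$ by Mayer--Vietoris. So the kernel of $H_1(C)\to H_1(C')$ has dimension at least that of the kernel in $G$, and the two coincide.
\end{proof}

Consider the quotient of $H_2(G;\Q)$ by $H_2(K;\Q)$ and the classes of tori. Choose a basis consisting of closed connected oriented surfaces $Z_i$ mapping to $G$. Choose it greedily, so that each such surface is a combination of basis elements of no greater area. Put $a_i=\area(Z_i)/2$, a positive integer. For a finite set $I$ of indices, let $V_I\subset H_1(G,K;D)$ be spanned by the images of the $H_1(Z_i;D)$ with $i\in I$.

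\begin{lemma}\label{half_lemma}
For every finite $I$ we have $\dim V_I\ge\sum_{i\in I}a_i$.
\end{lemma}
\begin{proof}
Choose finitely generated $L$ and $C<L\cap K$ so that these surfaces map to $L$ and span a subspace of dimension $\dim V_I$ in $H_1(L,C;D)$. Take the tower $T$ from Lemma~\ref{lifting_lemma}, and use coefficients in $D(T)$.

Let $\Sigma_j$ run over the orientable surfaces of negative Euler characteristic used to build $T$, where $j$ is the number of the floor. If $\Sigma_j$ has boundary, let $\Sigma_j'$ be a second copy, mapped to $T_{j-1}$ by the retraction. Otherwise let $\Sigma_j'$ be empty. The closed surfaces $\Delta_j=\Sigma_j-\Sigma_j'$ span $H_2(T;\Q)$ modulo $H_2(P;\Q)$ and tori. So in this quotient $Z_i=\sum_jA_{ij}\Delta_j$ for $i\in I$.

Map to $G$ and expand in our basis, $\Delta_j=\sum_iB_{ji}Z_i$. The $I\times I$ block of $AB$ is the identity. By Cauchy--Binet there is a set $J$ of floors for which the minors $A_{I,J}$ and $B_{J,I}$ are both nonsingular. A nonzero term of $\det B_{J,I}$ matches $I$ with $J$, and the greedy choice gives
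$$\sum_{i\in I}a_i\le\sum_{j\in J}\area(\Sigma_j).$$

For a rational vector $t=(t_j)$, let $c_t:H^1(T,P)\to H_1(T,P)$ be cap product with $\sum t_j\Delta_j$. For a space $U$ of such vectors, let $r(U)$ be the dimension of the sum of the images of the $c_t$ with $t\in U$. Tori and classes from $P$ have zero cap product, and cap product with $Z_i$ factors through $H_1(Z_i)$. So if $U$ is the row space of $A$, then $r(U)\le\dim V_I$. It remains to prove that whenever $U$ projects onto $\Q^J$,
$$r(U)\ge\sum_{j\in J}\area(\Sigma_j).$$

We induct on the largest $j$ for which $t_j$ is not identically zero on $U$. By Mayer--Vietoris, $H_1(T_{j-1},P)\oplus H_1(\Sigma_j)$ injects into $H_1(T,P)$, and dually $H^1(T,P)$ surjects onto $H^1(T_{j-1},P)\oplus H^1(\Sigma_j)$. Since $\partial\Sigma_j$ is acyclic, $c_t$ factors through these sums as a diagonal map $c_t'\oplus t_j\,\mathrm{PD}$, where $\mathrm{PD}$ is Poincar\'e duality on $\Sigma_j$. Therefore
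$$r(U)=\dim E+\area(\Sigma_j),$$
where $E$ is the sum of the images of the $c_t'$.

If $j\in J$, then $U'=U\cap\lbrace t_j=0\rbrace$ projects onto $\Q^{J\setminus j}$, and $r(U')\le\dim E$. If $j\notin J$, obtain $U'$ from $U$ by setting $t_j$ to zero. It still projects onto $\Q^J$. Its cap products differ from the $c_t'$ by multiples of cap product with $\Sigma_j'$, which has rank at most $\area(\Sigma_j)$. So $r(U')\le r(U)$. In both cases induction applies to $U'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{finite_proposition}]
We may assume that $x$ is homologous to some chain $x_0$ in $K$. Let $S_0$ be an admissible surface for $x-x_0$, and let $V_0$ be the image of $H_1(S_0;D)$ in $H_1(G,K;D)$. By Lemma~\ref{half_lemma}, the integer
$$\dim(V_0+V_I)-\sum_{i\in I}a_i$$
is nonnegative. Choose a finite set $I_0$ minimizing it, and let $Y_0$ be the disjoint union of $S_0$ and the $Z_i$ with $i\in I_0$. Choose $L$ so that $Y_0$ maps to $L$, and so that with $M=\langle L,K\rangle$, the space $H_1(Y_0;D)$ has the same kernel in $H_1(M,K;D)$ as in $H_1(G,K;D)$.

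Let $S$ be an admissible surface of degree $N$ for $x-x'$ in $G$. By Lemma~\ref{injective_lemma} there is an admissible surface $S_1$ for $x_0-x'$ in $K$. After dividing each surface by its degree, $S-S_0-S_1$ is a closed class. It is a sum of tori, a class from $K$, multiples of the $Z_i$ with $i\in I_0$, and $\sum_{i\in I}t_iZ_i$ for some finite $I$ disjoint from $I_0$.

For $i\in I$ give $Z_i$ a cell structure with one vertex, and fix an edge $e_0$ which is nontrivial in $G$. Every other edge, together with $e_0$, supports one $D$-cycle up to scale, and these cycles span $H_1(Z_i;D)$. By the choice of $I_0$, for each $I'\subset I$ the space $V_{I'}$ has dimension at least $\sum_{I'}a_i$ modulo $V_0+V_{I_0}$. By Rado's theorem on independent transversals \cite{Rado}, we can choose $a_i$ of the cycles from each $Z_i$ so that all are independent modulo $V_0+V_{I_0}$.

Let $\Sigma_i\subset Z_i$ be a regular neighborhood of $e_0$ and the chosen edges. It has area $a_i$, and the chosen cycles are a basis of its homology. It is $\pi_1$-injective in $G$, since otherwise a cycle in the Cayley graph of its image would be a linear relation. So its complement in $Z_i$ also has area $a_i$.

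Let $C<K$ be finitely generated and carry $S_1$ and the class from $K$. Consider
$$Y=Y_0\sqcup K(C,1)\sqcup\coprod_I\Sigma_i\longrightarrow K(M,1)\sqcup\coprod_I\Sigma_i\longrightarrow K(G,1).$$
A class in $H_1(Y;D)$ which dies in $G$ has no component on the $\Sigma_i$, by independence. Its image in $H_1(M;D)$ comes from $K$, by the choice of $L$, and so is zero by Lemma~\ref{injective_lemma}. Hence Lemma~\ref{extension_lemma} applies, once $M$ and then $G$ are replaced by large enough finitely generated subgroups.

Let $\phi$ be a homogeneous quasimorphism on $M$ with $\|[\delta\phi]\|\le1$. On $\Sigma_i$ take a class of norm $1$ with value $\pm2a_i$, the sign being that of $t_i$. Let $b'$ be the resulting extension. The complement of $\Sigma_i$ contributes at most $2a_i$ in absolute value, so $t_i\langle b',Z_i\rangle\ge0$ for $i\in I$. On all the other closed classes above, $b'$ vanishes. Thus
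$$2\,\area(S)/N\ge\langle b',S\rangle/N=\phi(x-x')+\sum_It_i\langle b',Z_i\rangle\ge\phi(x-x').$$
By \eqref{bavard_equation}, $\scl_M(x-x')\le\area(S)/2N$.
\end{proof}

\section{Long subwords can be cut away}\label{cutting_section}

In this section we cut a surface of arbitrary degree into two parts. The first can be replaced by a surface in $G$. The second has a boundary which avoids prescribed long words.

\subsection{Cones}

Let $U$ be a finite set of words. A {\em $U$-cone} is a function on chains in $G$ of one of the forms
$$\Phi(x)=d(x,y)+r\qquad\text{or}\qquad\Phi(x)=s(x-y)+r,$$
where $r\ge0$, and $y$ is respectively a chain or an internal chain avoiding $U$. Let $\FF_U$ be the closure of the set of $U$-cones under pointwise convergence in $[0,\infty]$. It is compact, it contains $s$, and its members satisfy $\Phi(x)\le d(x,x')+\Phi(x')$.

\begin{definition}
The function $\Phi$ {\em descends at $x$} to a set $\mathcal C$ of chains if
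$$\Phi(x)=\inf_{x'\in\mathcal C}\bigl(d(x,x')+\Phi(x')\bigr).$$
\end{definition}

\begin{lemma}\label{compact_lemma}
Let $x$ be a chain, $\mathcal S\subset G$ a finite set, and $B>0$. Consider the chains $\sum t_iw_i$ homologous to $x$ in $G$, where the $w_i$ are words in $\mathcal S$ and $\sum|t_i|\,|w_i|_{\mathcal S}\le B$. They form a totally bounded set for $\scl_L$, for some finitely generated $L<G$.
\end{lemma}
\begin{proof}
Choose $L$ so that $H_1(\langle\mathcal S\rangle;\Q)$ has the same kernel in $L$ as in $G$. Cutting each word into pieces of length at most $m$ moves such a chain a distance at most $B/m$. The results lie in a bounded subset of a finite dimensional affine space, on which $\scl_L$ of differences is a finite seminorm.
\end{proof}

The next two lemmas follow the same scheme. Fix $x$, written with cyclically reduced terms and positive coefficients, and fix $B$ and $\epsilon$. Let $\Phi$ be a $U$-cone with $\Phi(x)<B$; we may take $r=0$. For almost all $n$ there is an admissible surface $S$ for $x_n-y_n$, of some degree $N$, with $\area(S)/2N\le\Phi(x)+\epsilon$. By Culler's lemma (\cite{Culler}; see also \cite{CW}, \S~3.2) we may take it to be a union of annuli and a thickened fatgraph. Its boundary has at most $6\,\area(S)$ corners, i.e.\ points lying over vertices. If $\Phi=d(\cdot,y)$, we take $N$ independent of $n$.

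We will cut $S$ into a subsurface $R$, containing the boundary over $x$, and a subsurface $S'$, containing the boundary over $y$. The cutting curves will be labelled by words in a finite set $\mathcal S\subset G$, with total length $O(N)$. Here $\mathcal S$ and the constant depend on $x$, $U$ and $B$, but not on $\Phi$ or $n$. Dividing the labels by $N$ gives a chain $x'(n)$ in $G$, and we will show that
\begin{equation}\label{cut_equation}
d(x,x'(n))\le\frac{\area(S)-\area(S')}{2N}+o(1).
\end{equation}

Given this, Lemma~\ref{compact_lemma} provides a finite $\epsilon$-net, independent of $\Phi$. One member $x'$ of the net is close to $x'(n)$ for almost all $n$. The surfaces $S'$ then show that $\Phi(x')\le\lim\area(S')/2N+\epsilon$. This holds for $\Phi=d(\cdot,y)$ too, because in that case the topology and boundary labels of $S'$ are almost constant, so the $S'$ define a surface in $G$. Hence
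$$\Phi(x)\ge B\qquad\text{or}\qquad\min_{x'\text{ in the net}}\bigl(d(x,x')+\Phi(x')\bigr)\le\Phi(x)+3\epsilon.$$
This condition is closed, so it holds for every $\Phi\in\FF_U$.

In proving \eqref{cut_equation} we use one more observation. The shortest word in a fixed finite subset of $G$ which is killed by $\pi_n$, but is nontrivial in $G$, has length tending to infinity. So among curves of total length $O(N)$ which bound disks in $S$, all but $o(N)$ have labels which are trivial in $G$.

\subsection{Removing infinite powers}

Let $U$ be a marker system. A word is {\em tame} if it has finite height over the base consisting of the letters and the words avoiding $U$. A chain is tame if its terms are. A primitive word $a$, up to cyclic permutation and inversion, is a {\em bad period} of $w$ if $a^\infty$ contains a marker and $w$ contains an infinite power of $a$.

A word of height $t+1$ is a concatenation of finitely many words of height at most $t$, and at most one infinite power of such a word. An infinite power of $a$ in a finite concatenation has an infinite part in one piece. If it lies in $c^\infty$, then either $a$ is the root of $c$, or that root is longer than $a$ and $c$ contains an infinite power of $a$. Induction on height now gives three facts about a tame word:
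\begin{itemize}
\item it has finitely many bad periods;
\item if it has none, it contains finitely many occurrences of markers;
\item if $a$ is a bad period and no bad period is longer, it contains finitely many maximal infinite powers of $a^{\pm1}$.
\end{itemize}

The proof of the next lemma adapts the surgery argument of \cite{Cal_sails}.

\begin{lemma}\label{surgery_lemma}
If $x$ is tame, every $\Phi\in\FF_U$ descends at $x$ to the tame chains with no bad periods.
\end{lemma}
\begin{proof}
Let $a$ be a longest bad period of $x$. Write each term of $x$ as a concatenation $u_0a^{m_1}u_1\cdots a^{m_k}u_k$, where the $m_i$ are infinite and no $u_i$ contains an infinite power of $a^{\pm1}$. Call the $a^{m_i}$ {\em runs}. Let $\mathcal S$ consist of $a$ and all the $u_i$. Finite words in $\mathcal S$ are tame, and their bad periods are bad periods of $x$ other than $a$. By induction it suffices to carry out the scheme above.

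Whenever a copy of $a$ in a run faces a copy of $a^{-1}$ in a run across an edge of $S$, take the rectangle between them. We claim that only $O(N)$ copies are left unpaired. Subdivide the runs on $\partial S$ at corners, and at points facing the ends of runs and of the $u_i$. This gives $O(N)$ intervals. An interval facing some $u_i$ has bounded exponent. So does one facing $y$, because $y$ avoids $U$. In an interval facing a run, all but boundedly many copies are paired, because $a$ is primitive and is not conjugate to $a^{-1}$. This proves the claim.

Let $P$ be the union of the rectangles, disjoint collars of the runs, and any disks of the complement which these enclose. Let $R$ be the union of $P$ with a collar of the whole boundary over $x$, and let $S'$ be the rest. The curves $R\cap S'$ are labelled by words in $\mathcal S$. The curves $\partial P$ are labelled by words in $a$ and the $a^{m_i}$, which generate an abelian subgroup $A<G$. Both have total length $O(N)$.

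Let $z\in A$ be the sum of the labels on $\partial P$. Its exponent is $N\ell+O(N)$, where $\ell$ is a fixed rational combination of the $m_i$ and the second term is an ordinary integer. Since $P$ maps to the circle $a$, we have $\pi_n(z)=0$. So $\ell$ has bounded coordinates and is an ordinary rational number. Therefore $z=0$, and the labels on $\partial P$ form a chain with $\scl_A=0$.

In $R$, replace $P$ by a collar of $\partial P$. The labels define a map of the resulting surface $R^\circ$ to $G$. Let $\nu$ be the number of disks among the components of $P$ and $S'$. By additivity of Euler characteristic,
$$-\chi(R^\circ)-\nu\le\area(S)-\area(S').$$
All but $o(N)$ of the corresponding boundary curves of $R^\circ$ can be capped off in $G$. This creates no disks or spheres, since each affected component has boundary over $x$. Inequality \eqref{cut_equation} follows.
\end{proof}

\subsection{Removing long words}

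\begin{lemma}\label{cutting_lemma}
Let $K$ be divisible, let $W$ be a finite set of long words, and let $B,\epsilon>0$. There is a good marker system $U$ with the following properties. Every member of $W$ contains a marker. If $x$ is tame and $\Phi\in\FF_U$ satisfies $\Phi(x)<B$, then some $x'$ avoiding $W$ satisfies
$$d(x,x')+\Phi(x')\le\Phi(x)+\epsilon.$$
\end{lemma}
\begin{proof}
Passing to subwords, we may assume the members of $W$ are aperiodic. Take $m$ large compared to $B/\epsilon$, and choose $U$ so that each member of $W$ contains $43m$ disjoint markers. By Lemma~\ref{surgery_lemma} we may assume that $x$ has no bad periods. Each term of $x$, read as a cyclic word, then either avoids $U$ or is cut into finitely many blocks. Terms of the first kind are passed to $x'$ unchanged. Let $\mathcal S$ consist of these terms and the blocks.

Call a block on $\partial S$ {\em paired} if it lies along an edge and exactly faces another block. A marker lying along an edge faces a marker, which cannot be in $y$. So a block is paired unless it contains a corner, or it contains or faces an endpoint of a marker which contains a corner. Since $U$ is good, there are $O(\area(S))$ unpaired blocks, with an absolute constant.

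Let $R$ be the union of a collar of the boundary over $x$ with the rectangles between paired blocks. It maps to $G$, and capping off as before gives \eqref{cut_equation}. The new terms of $x'(n)$ are made of the unpaired blocks. Cut them into products of at most $m$ blocks, at a cost $O(B/m)$, and choose the net among chains of this kind.

If $g$ is a product of $m$ blocks, then $g^{21}$ is a concatenation of at most $21m$ subwords of blocks. It contains at most $42m$ disjoint markers, and hence no member of $W^{\pm1}$. So after cyclic reduction, the chains in the net avoid $W$.
\end{proof}

\section{Infinite fillings can be rounded}\label{rounding_section}

Repeated cutting produces an infinite sum of triangles with real coefficients. In this section we round it to a finite sum with the same effect on long words. Throughout, $K$ is a divisible full subgroup.

\subsection{Counting functions}

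We {\em pad} a word $g$ by writing it as $\#g\#$. A {\em pattern} is a subword of a padded word, and it is long if its letters form a long word. Following Brooks \cite{Brooks}, let $\kappa(g)$ be the function on patterns which counts occurrences in $\#g\#$ minus occurrences in $\#g^{-1}\#$. For cyclically reduced $g$, let $\bar\kappa(g)$ be the same difference, counted per period in $g^\infty$ and $g^{-\infty}$. Extend both linearly to internal chains. We call the results {\em counting functions}.

The value of a counting function $f$ on a word is the sum of its values on the extensions of that word by one symbol. So if $a$ is primitive, $k\ge2$, and $w$ is a prefix of $a^\infty$ extending $a^k$, then
\begin{equation}\label{period_equation}
f(w)=f(a^k)-\sum f(py),
\end{equation}
where $p$ runs over proper prefixes of $w$ extending $a^k$, and the symbol $y$ breaks the period. Each $py$ is aperiodic.

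A {\em gauge} consists of two good marker systems $U_1,U_2$, a real number $0<\eta\le1$, and $m\in\N^*$ with $1/m\le\eta$. The {\em weight} $\wt(w)$ of a pattern is $\eta$ times the number of occurrences of $U_1$ in it, plus $1/m$ times the number of occurrences of $U_2$. Weight is additive under concatenation up to $160\eta$.

Let $p$ be an occurrence of $U_2$ in a padded or periodic word. Extend $p$ on each side by the shortest word which has weight at least $2$ or ends in $\#$. The result, with $p$ distinguished, is the {\em window} of $p$. Any given point lies in the windows of only $O(m)$ occurrences. For a counting function $f$, let $\|f\|$ be the supremum over all gauges of the standard part of
$$\frac1m\sum_{\text{windows }v}|f(v)|.$$

If $c$ is a triangle, occurrences inside its legs cancel in $\kappa(\partial c)$, and only those crossing the centre remain. So $\|\kappa(\partial c)\|=O(1)$. Similarly $\|\kappa(g)-\bar\kappa(g)\|=O(1)$. Using \eqref{fill_equation} and dilution, we get for chains in $G$
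\begin{equation}\label{norm_equation}
\|\kappa(x)\|=O(\fil(x)),\quad\|\kappa(x)-\bar\kappa(x)\|=O(|x|_1),\quad\|\bar\kappa(x)\|=O(\scl_G(x)).
\end{equation}

\subsection{Rounding}

\begin{proposition}\label{rounding_proposition}
Let $f$ be a counting function with values in $\Z^*$. Let $c_j$ be a sequence of $2$-chains in $G$ which is Cauchy for the $\ell^1$ norm, with $\|f-\kappa(\partial c_j)\|\to0$. For every $\epsilon>0$ there are a $2$-chain $c$ with $\lim|c-c_j|_1\le\epsilon$, and a finite set $W$ of long words, such that $f=\kappa(\partial c)$ on all long patterns avoiding $W$.
\end{proposition}

The idea is that modulo $\Z$ the coefficients form a flow on a forest, with few sources. Such a flow rarely branches, and a flow without branching survives rounding.

\begin{proof}
{\bf Step 1: turns.} Let $\mathcal D$ be the disjoint union of $K$ and the set of germs. By Lemma~\ref{germ_lemma}, $K$ acts freely on $\mathcal D$. Choose one germ $\xi$ in each orbit of germs, call it a {\em ray}, and choose a word $r_\xi$ with this germ. Extend this to an equivariant map $\alpha\mapsto r_\alpha$ from $\mathcal D$ to $G$, with $r_k=k$ for $k\in K$.

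A {\em turn} is the orbit of an ordered pair $e=(\alpha,\alpha')$ of distinct elements of $\mathcal D$. Its {\em line} is the word $r_\alpha^{-1}r_{\alpha'}$. Turns are the oriented edges of a graph with vertex set $\mathcal D/K$. A $1$-chain $\nu$ on this graph is {\em balanced} if its boundary vanishes at every ray. For finitely supported $\nu$, let $f_\nu$ be $\kappa$ of the corresponding combination of lines.

Each leg of a triangle determines an element of $\mathcal D$: its germ if it is long, and itself otherwise. So a triangle determines a cycle of three turns, and a $2$-chain $c$ determines a balanced chain $\mu(c)$. We need two observations.
\begin{itemize}
\item[(a)] We have $\kappa(\partial c)=f_{\mu(c)}$ on all patterns avoiding some finite set $W(c)$ of long words. Indeed, replacing each leg by its representative keeps a long prefix of every long leg, and only occurrences crossing the centre count.
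\item[(b)] If $\nu$ is finitely supported, rational and balanced, then $f_\nu=\kappa(\partial c)$ on long patterns, for some $c$ with $|c|_1\le2|\nu|_1$. Indeed, two triangles split a line $r_\xi^{-1}kr_\zeta$ into its three factors. The terms $r_\xi$ cancel in the sum, and $k$ is short.
\end{itemize}

Let $\mu=\lim\mu(c_j)$, an $\ell^1$ chain. For an even integer $N$, choose an odd function $\rem:\R\to\R$ of period $1$ such that $t-\rem(t)$ is a nearest multiple of $1/N$. Put $\mu'=\mu-\rem(\mu)$. This is finitely supported and rational, and for large $N$ we have $|\mu'-\mu|_1<\epsilon/4$. By (a) and (b), it suffices to prove that {\em $\mu'$ is balanced, and $f=f_{\mu'}$ on all long patterns avoiding some finite set of long words}.

\medskip
{\bf Step 2: choices.} Write $\langle t\rangle$ for the distance from $t$ to $\Z$. Call a turn {\em heavy} if $\langle\mu_e\rangle\ge\theta$, and {\em light} otherwise. Choose $\theta>0$ so that the sum of $\langle\mu_e\rangle$ over light turns is very small compared to $1/N$. Choose $0<\gamma\le\theta$ so that if $e$ is heavy and $e'$ is any turn, $\langle\mu_e+\mu_{e'}\rangle$ is either $0$ or at least $\gamma$. Take $\delta$ very small compared to $\gamma/N$, and $j$ with
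$$|\mu-\mu(c_j)|_1\le\delta,\qquad\|f-\kappa(\partial c_j)\|\le\delta.$$
Let $\EE$ be a finite set of turns, closed under reversal, which supports $\mu(c_j)$ and $\mu'$.

For each ray $\xi$ at an end of a turn in $\EE$, remove a short prefix from $r_\xi$, and call the rest the {\em tail} of $\xi$. Take the prefixes long enough for the following to hold. The padded line of each $e\in\EE$ consists of a short {\em core}, together with a padded tail for each end of $e$ which is a ray. Two distinct turns which begin at the same ray differ at a symbol in their cores.

Take $\eta$ very small compared to $\delta/(|\EE|+|\mu|_1+1)$. By Lemma~\ref{marker_lemma}, choose $U_1$ so that each tail and each member of $W(c_j)$ contains at least $10/\eta$ markers.

Now let $w$ be any long aperiodic pattern avoiding $U_1$. Choose $U_2$ among subwords of $w^{\pm1}$, so that the number $m$ of its occurrences in $w$ is at least $1/\eta$. This completes a gauge in which $\wt(w)=1$. The markers $U_1$ contribute at most $4+O(\eta)$ to the weight of a window, so windows avoid $W(c_j)$.

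\medskip
{\bf Step 3: a forest.} Call an occurrence $p$ of $U_2$ in a tail {\em near} if the part of the tail between $p$ and the core has weight less than $2-160\eta$, and {\em far} if this weight is at least $2$. The window of a near occurrence contains the core, and the window of a far one misses it. Each line has $O(m)$ near occurrences, and $O(\eta m)$ occurrences which are neither near nor far.

Define an internal bipartite graph $\Lambda$. It has one vertex for each window. It also has a {\em ray vertex} for each choice of a ray, a near occurrence in its tail, and one of the labels ``initial'' and ``terminal''. For each $e\in\EE$ and each near occurrence $p$ in the line of $e$, an edge joins the window of $p$ to the corresponding ray vertex. Give this edge the weight $\mu_e$.

We claim that $\Lambda$ is a forest. Suppose it has an embedded cycle, and align all the windows in the cycle along $p$. Consecutive windows agree on one side of $p$. On the other side they diverge at a point of their cores. On a side where there is some divergence, let $q$ be the point of divergence nearest to $p$. Then all the windows agree from $p$ to $q$. The symbol following $q$ changes at least twice around the cycle, so two different ray vertices have $q$ as their point of divergence.

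At such a vertex, with ray $\xi$, the word from $q$ through $p$ is long. Its germ is $k\xi$, where $k\in K$ is the word from $q$ to the start of $r_\xi$. By Lemma~\ref{germ_lemma} the germ determines $\xi$ and $k$, and these determine the position of $p$ in the tail. So the two ray vertices are equal. This contradiction proves the claim.

\medskip
{\bf Step 4: rounding the flow.} Set $f=0$ on ray vertices. The {\em error} at a vertex $v$ is $f(v)$ minus the sum of the weights of its edges.

If $\nu$ is balanced and supported in $\EE$, the far occurrences cancel in $f_\nu$. So $f_\nu(v)$ is the sum of $\nu_e$ over the edges at $v$, apart from the contribution of $O(\eta m)$ occurrences in each line. Taking $\nu=\mu(c_j)$, we see that the total absolute error is $O(\delta m)$.

Work modulo $\Z^*$, so that the weights at a vertex sum to minus its error. Repeatedly delete a leaf whose edge is light, subtracting its error from that of its neighbor. This preserves the congruences and does not increase the total error. In the remaining forest every leaf has error at least $\gamma$. So there are $O(\delta m/\gamma)$ leaves, and hence $O(\delta m/\gamma)$ vertices of valence at least $3$. The same bound holds for vertices with error at least $\gamma$.

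Any other vertex with a heavy edge has valence $2$ in this forest. By the choice of $\gamma$, its two edges are both heavy and have opposite weights modulo $\Z$. So their remainders cancel. Back in $\Lambda$, consider
$$f(v)-\sum_{\text{edges at }v}\mu_e'\;=\;\text{error}(v)+\sum_{\text{edges at }v}\rem(\mu_e).$$
The left side is a multiple of $1/N$. The light edges contribute at most $O(m)\sum_{\text{light}}\langle\mu_e\rangle$ to the right side, in total over all $v$. By our choices, both sides vanish at all but $m/100$ vertices.

\medskip
{\bf Step 5: conclusion.} Each tail has a long prefix avoiding $U_1$. For a given ray $\xi$, take $w$ inside such a prefix. The first $m$ occurrences of $U_2$ in the tail are then near. At each of the corresponding initial ray vertices, the left side above is, up to sign, the boundary of $\mu'$ at $\xi$. So this boundary vanishes, and $\mu'$ is balanced.

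Return to an arbitrary $w$ as in Step 2, and put $f'=f-f_{\mu'}$. Since $\mu'$ is balanced, $f'$ vanishes on all but $m/50$ windows. For each of the $m$ occurrences $p$ in $w$, the number $f'(w)$ is the sum of $f'$ over the windows which extend $w$ and are centred at $p$. Since $w$ is aperiodic, a window arises in this way from at most $20$ choices of $p$. So if $f'(w)\ne0$, then $f'$ is nonzero on at least $m/20$ windows. Hence $f'(w)=0$.

Finally, delete the last letter of each member of $U_1$. By \eqref{period_equation} with $k=2$, the function $f'$ vanishes on every long pattern which avoids the resulting words.
\end{proof}

\subsection{Limits of chains avoiding long words}

\begin{proposition}\label{closing_proposition}
Let $\xi$ be a point in the completion of the space of chains in $G$ with respect to $d$. Suppose that for every finite set $W$ of long words, $\xi$ is a limit of chains avoiding $W$. Then $\xi$ is a limit of chains in $K$.
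\end{proposition}
\begin{proof}
By dilution, choose chains $x_j$ with $d(x_j,\xi)+|x_j|_1\le2^{-j}$. By \eqref{fill_equation} there is a Cauchy sequence $c_j$ with $\partial c_j=x_0-x_j$. For any gauge there are diluted chains $x'$ avoiding $U_2$ as close to $\xi$ as we like, and $\kappa(x')$ vanishes on windows. So $\|\kappa(x_j)\|\to0$ by \eqref{norm_equation}.

After clearing denominators, apply Proposition~\ref{rounding_proposition} to $f=\kappa(x_0)$. We get a chain $z=x_0-\partial c$ with $\limsup\fil(z-x_j)\le\epsilon$, such that $\kappa(z)$ vanishes on all long patterns avoiding some finite set $W$. Enlarge $W$ to contain the long terms of $z$. Choose a good marker system $U$ with six disjoint markers in each member of $W$.

Let $\beta(g)$ be the sum of the blocks of $g$, an internal chain, and extend $\beta$ linearly. We claim that $\beta(z)$ is the sum $z_0$ of the short terms of $z$. Define the {\em context} of a block in a padded word by extending it on each side by the shortest word which contains a marker or ends in $\#$. Any marker with an endpoint on the block lies in the context, since no marker contains another. So every occurrence of the context exhibits the same block, with the same context. A context has at most five disjoint markers, so it avoids $W$. Contexts in long terms of $z$ contain markers, so they are long. Thus $\kappa(z)$ vanishes on them, and the blocks of the long terms cancel. This proves the claim.

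By Lemma~\ref{tripod_lemma}, $\beta$ takes the boundary of a triangle to a sum of $O(1)$ elements with trivial product. Hence $\scl_G(\beta(u))=O(\fil(u))$ for every null-homologous chain $u$. Take $x'$ avoiding $U$, very close to $\xi$ and very dilute. Then $\beta(x'-z)=x'-z_0$, so $d(x',z_0)=O(\epsilon)$.
\end{proof}

\section{Stable commutator length passes to the limit}\label{limit_section}

For a full subgroup $K$, let $\FF_K$ be the intersection of the $\FF_U$ over all finite sets $U$ of long words. If $K'\subset K$ then $\FF_{K'}\subset\FF_K$.

\begin{lemma}\label{ekeland_lemma}
Let $\Phi\ge0$ be a finite $1$-Lipschitz function on a pseudo-metric space. Suppose it descends at every point to each of a family of subsets. Given $x$ and $0<\epsilon<1$, there is a point $\xi$ of the completion, in the closure of each of the subsets, with $(1-\epsilon)d(x,\xi)+\Phi(\xi)\le\Phi(x)$.
\end{lemma}
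\begin{proof}
Ekeland's variational principle \cite{Ekeland} gives a point $\xi$ satisfying this inequality, and also $\Phi(\xi)\le(1-\epsilon)d(\xi,\zeta)+\Phi(\zeta)$ for all $\zeta$. By continuity $\Phi$ descends at $\xi$. If $d(\xi,\zeta)+\Phi(\zeta)\le\Phi(\xi)+\delta$, then $d(\xi,\zeta)\le\delta/\epsilon$.
\end{proof}

\begin{proposition}\label{descent_proposition}
Fix any base $\HH_0$ and any chain $x$ in $G$. For every cut $\tau$, every $\Phi\in\FF_{K_\tau}$ descends at $x$ to the chains in $K_\tau$.
\end{proposition}
\begin{proof}
Call a cut {\em reachable} if the statement holds for it. The cut $\N^*$ is reachable.

\medskip
{\bf Claim 1:} {\em if all cuts strictly larger than $\tau$ are reachable, so is $\tau$.}

Put $K=K_\tau$. Let $\Phi\in\FF_K$ with $\Phi(x)<\infty$, let $W$ be a finite set of long words, and let $\epsilon>0$. Take $U$ from Lemma~\ref{cutting_lemma}. Let $t+1$ be the least height of a marker, and let $\lambda$ be the smallest cut containing $t$. Then $\lambda$ is strictly larger than $\tau$, and all words in $K_\lambda$ are tame for $U$. Descending first to $K_\lambda$ and then applying the lemma, we find a chain $x_{W,\epsilon}$ avoiding $W$ with
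$$d(x,x_{W,\epsilon})+\Phi(x_{W,\epsilon})\le\Phi(x)+2\epsilon.$$

We need the same statement at every chain, not just at $x$. By compactness and Zorn's lemma, $\Phi$ lies below a pointwise maximal member of $\FF_K$ with the same value at $x$. It suffices to treat that member, so assume $\Phi$ is maximal. The $W$-cones
$$\Psi_{W,\epsilon}=d(\cdot,x_{W,\epsilon})+\Phi(x_{W,\epsilon})$$
lie above $\Phi$. As $W$ grows and $\epsilon\to0$, any cluster point of these lies in $\FF_K$ and agrees with $\Phi$ at $x$, so it equals $\Phi$. Thus $\Psi_{W,\epsilon}\to\Phi$ pointwise. It follows that for every $W$, the function $\Phi$ descends at every chain to the chains avoiding $W$.

Apply Lemma~\ref{ekeland_lemma} to the chains homologous to $x$. By Proposition~\ref{closing_proposition}, the point $\xi$ is a limit of chains in $K$. Since $d(x,\xi)+\Phi(\xi)\le\Phi(x)/(1-\epsilon)$, the claim follows.

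\medskip
{\bf Claim 2:} {\em if $\tau$ is reachable and is the union of the smaller cuts, then all sufficiently large smaller cuts are reachable.}

Put $K=K_\tau$, and take $L$ from Proposition~\ref{finite_proposition}. By Lemma~\ref{splitting_lemma}, for all large enough cuts $\tau'$ below $\tau$ we have
$$\langle L,K\rangle=\langle L,K_{\tau'}\rangle*_{K_{\tau'}}K.$$
If $x'$ is a chain in $K$, then $d(x,x')$ is computed by surfaces in this amalgam. Make such a surface transverse to the edge space, remove inessential circles of intersection, and cut along the rest. This shows that $d(x,x')$ is the infimum of $d(x,x'')+d(x'',x')$ over chains $x''$ in $K_{\tau'}$. Any $\Phi\in\FF_{K_{\tau'}}$ descends at $x$ to $K$, and satisfies $\Phi(x'')\le d(x'',x')+\Phi(x')$. So it descends at $x$ to $K_{\tau'}$.

\medskip
Consider the cuts which are reachable together with all larger cuts, and let $\tau$ be their intersection. By Claim~1, $\tau$ is one of them. Suppose $\tau\ne\N$, and let $\tau'$ be the union of all smaller cuts. If $\tau'\ne\tau$, Claim~1 shows that $\tau'$ is reachable. If $\tau'=\tau$, Claim~2 applies. Either way the minimality of $\tau$ is contradicted. So every cut is reachable.
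\end{proof}

\begin{theorem}[Convergence Theorem]\label{limit_theorem}
For every chain $x$ in $G$ there is a finitely generated subgroup $L<G$ with $\scl_L(x)=\lim\scl_F(x_n)$.
\end{theorem}
\begin{proof}
Take the base consisting of words of length at most $1$. By Proposition~\ref{descent_proposition}, the function $s$ descends at $x$ to the chains of finite height. These are tame for the marker system consisting of all letters. For this system, a tame word with no bad periods has finite length. So by Lemma~\ref{surgery_lemma}, $s$ descends at $x$ to the chains $x'$ in $F$.

For these chains $s(x')=\scl_F(x')\ge\scl_G(x')$. Hence $s(x)\ge\scl_G(x)$, and the two are equal. Now apply Proposition~\ref{finite_proposition} with $K$ trivial.
\end{proof}

\begin{corollary}
For all $B,\epsilon>0$ there is an $N$ such that $\cl(g^N)/N\le\scl(g)+\epsilon$ for every $g\in[F,F]$ with $\scl(g)\le B$.
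\end{corollary}
\begin{proof}
Otherwise choose $g_n$ for which the inequality fails with $N=n!$, and let $g=(g_n)\in G$. By the theorem, $\cl_G(g^N)/N<s(g)+\epsilon/2$ for some $N$. For almost all $n$ we get $\cl(g_n^{n!})/n!\le\cl(g_n^N)/N<\scl(g_n)+\epsilon$.
\end{proof}

\section{The spectrum is well-ordered}\label{order_section}

Theorem~\ref{limit_theorem} already shows that the values of $\scl$ on elements are well-ordered. For chains we need one more result.

\begin{theorem}[Component Theorem]\label{component_theorem}
For every $B$ there is a $k$ such that every integral chain with $\scl\le B$ is equal in $B_1^H(F)$ to a sum of at most $k$ elements of $F$.
\end{theorem}
\begin{proof}
If not, there is an internal chain $\Gamma=\sum n_ig_i$ with infinitely many terms and $s(\Gamma)<\infty$. Here $0\ne n_i\in\Z^*$, and the $g_i$ are primitive, distinct up to conjugacy and inversion, and listed in order of nonincreasing length. Put $f=\bar\kappa(\Gamma)$.

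For all large $M\in\N^*$ we have $f(g_i^M)=n_i$. By \eqref{period_equation} there is an aperiodic word $w_i$ with $f(w_i)\ne0$, consisting of a prefix of $g_i^\infty$ extending $g_i^{12}$ and at most one more letter. By Ramsey's theorem there is an infinite set $J\subset\N$ such that the condition
$$g_j^{4}\text{ or }g_j^{-4}\text{ occurs in }g_i^\infty$$
holds either for no pair $i<j$ in $J$, or for every such pair.

Suppose it holds for none. A letter in an occurrence of $w_j^{\pm1}$ has five full periods $g_j^{\pm1}$ next to it on one side. So each side accounts for at most one $j\in J$, and each letter lies in $O(1)$ occurrences of these words. For any finite $J_0\subset J$ and any signs, the quasimorphism $g\mapsto\sum_{j\in J_0}\pm\kappa(g)(w_j)$ therefore has defect $O(1)$, in almost every coordinate. For suitable signs its homogenization is at least $|J_0|$ on $\Gamma$. This contradicts $s(\Gamma)<\infty$.

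So the condition holds for every pair, and $3|g_j|<|g_i|$ by Fine--Wilf. Hence for $i\in J$, every subword of $g_i^\infty$ of length $2|g_i|$ contains some $g_j^{\pm4}$ with $j\in J$. Let $K$ be the set of words avoiding all $g_j^4$ with $j\in J$. By the previous sentence $K$ is closed under products, and each word outside $K$ is a concatenation of two such words. If a power of a cyclically reduced word $c$ contains $g_j^4$, then so does $c^5$, again by Fine--Wilf. So $K$ is full and divisible. The $g_j$ with $j\in J$ are long, and any given long word occurs in only finitely many $g_i^{\pm\infty}$.

Let $\mathcal X$ be the set of internal chains $\Gamma-z$, where $z$ is a null-homologous chain in $G$. It carries the pseudo-metric $d$, and $s$ is $1$-Lipschitz on it. We claim that for each finite set $W$ of long words, $s$ descends at each $\Gamma'\in\mathcal X$ to the members avoiding $W$.

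To see this, take $U$ from Lemma~\ref{cutting_lemma}. Write $\Gamma'=x-y$, where $x$ is a finite chain and $y$ avoids $U$, and hence $W$. Put $\Phi=s(\cdot-y)$. Apply Proposition~\ref{descent_proposition} with $\tau=\N$ and the base of words avoiding $U$; this base contains the terms of $y$. We find that $\Phi$ descends at $x$ to the tame chains. Lemma~\ref{cutting_lemma} now proves the claim.

By Lemma~\ref{ekeland_lemma}, some point $\xi$ of the completion of $\mathcal X$ is a limit of members avoiding $W$, for every $W$. Choose $\Gamma-z_j$ converging rapidly to $\xi$, with the $z_j$ increasingly dilute. By \eqref{fill_equation}, $z_j=\partial c_j$ for a Cauchy sequence $c_j$. By \eqref{norm_equation}, $\|\bar\kappa(\Gamma-z_j)\|\to0$, and therefore $\|f-\kappa(\partial c_j)\|\to0$.

Proposition~\ref{rounding_proposition} gives a $2$-chain $c$ with $f=\kappa(\partial c)$ on all long patterns avoiding some finite set $W$. Choose $j\in J$ so that all powers of $g_j$ avoid $W$. For large $M$ the word $g_j^M$ is longer than every term of $\partial c$. Then $n_j=f(g_j^M)=0$, a contradiction.
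\end{proof}

\begin{theorem}[Well-Ordering Theorem]\label{order_theorem}
The set of values of $\scl$ on integral chains in $B_1^H(F)$ is a well-ordered subset of $\R$.
\end{theorem}
\begin{proof}
Suppose there are integral chains $x_n$ for which $\scl(x_n)$ strictly decreases to a limit $r$. By Theorem~\ref{component_theorem} we may write each as a sum of $k$ elements, so they define a chain $x$ in $G$. By Theorem~\ref{limit_theorem}, $\scl_L(x)=r$ for some finitely generated $L$. For almost all $n$ the homomorphism $\pi_n:L\to F$ takes $x$ to $x_n$. Hence $\scl(x_n)\le r$, a contradiction.
\end{proof}

The proof gives no estimate for the size of any gap, and no upper bound for the order type, which is at least $\omega^\omega$ by \cite{CW}.

\begin{question}
Is the order type of the spectrum exactly $\omega^\omega$? What is the least value greater than $1/2$?
\end{question}

\begin{thebibliography}{99}

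\bibitem{BMR} G. Baumslag, A. Myasnikov and V. Remeslennikov, {\em Algebraic geometry over groups I}, J. Algebra {\bf 219} (1999), 16--79.

\bibitem{Brooks} R. Brooks, {\em Some remarks on bounded cohomology}, Ann. of Math. Stud. {\bf 97} (1981), 53--63.

\bibitem{BK} K. Brown and O. Kharlampovich, {\em Quantifying separability in limit groups via representations}, arXiv:2303.03644.

\bibitem{BBFIPP} M. Bucher, M. Burger, R. Frigerio, A. Iozzi, C. Pagliantini and M. B. Pozzetti, {\em Isometric embeddings in bounded cohomology}, J. Topol. Anal. {\bf 6} (2014), 1--25.

\bibitem{Cal_rational} D. Calegari, {\em Stable commutator length is rational in free groups}, J. Amer. Math. Soc. {\bf 22} (2009), 941--961.

\bibitem{Cal_scl} D. Calegari, {\em scl}, MSJ Memoirs {\bf 20}, Mathematical Society of Japan, 2009.

\bibitem{Cal_sails} D. Calegari, {\em Scl, sails and surgery}, J. Topol. {\bf 4} (2011), 305--326.

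\bibitem{CW} D. Calegari and A. Walker, {\em Isometric endomorphisms of free groups}, New York J. Math. {\bf 17} (2011), 713--743.

\bibitem{Chen} L. Chen, {\em Scl in graphs of groups}, Invent. Math. {\bf 221} (2020), 329--396.

\bibitem{Culler} M. Culler, {\em Using surfaces to solve equations in free groups}, Topology {\bf 20} (1981), 133--145.

\bibitem{DH} A. Duncan and J. Howie, {\em The genus problem for one-relator products of locally indicable groups}, Math. Z. {\bf 208} (1991), 225--237.

\bibitem{Ekeland} I. Ekeland, {\em On the variational principle}, J. Math. Anal. Appl. {\bf 47} (1974), 324--353.

\bibitem{FM} S. P. Fisher and I. Morales, {\em The Hanna Neumann Conjecture for graphs of free groups with cyclic edge groups}, arXiv:2311.12910.

\bibitem{FS} K. Fujiwara and Z. Sela, {\em The rates of growth in a hyperbolic group}, Invent. Math. {\bf 233} (2023), 1427--1470.

\bibitem{Gaboriau} D. Gaboriau, {\em G\'en\'erateurs ind\'ependants pour les syst\`emes d'isom\'etries de dimension un}, Ann. Inst. Fourier {\bf 47} (1997), 101--122.

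\bibitem{Jaikin} A. Jaikin-Zapirain, {\em Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.

\bibitem{JL} A. Jaikin-Zapirain and D. L\'opez-\'Alvarez, {\em The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. {\bf 376} (2020), 1741--1793.

\bibitem{KM} O. Kharlampovich and A. Myasnikov, {\em Irreducible affine varieties over a free group II}, J. Algebra {\bf 200} (1998), 517--570.

\bibitem{Kourovka} E. I. Khukhro and V. D. Mazurov (eds.), {\em Unsolved problems in group theory. The Kourovka notebook}, arXiv:1401.0300.

\bibitem{Kielak} D. Kielak, {\em Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. {\bf 33} (2020), 451--486.

\bibitem{Kochloukova} D. Kochloukova, {\em On subdirect products of type $FP_m$ of limit groups}, J. Group Theory {\bf 13} (2010), 1--19.

\bibitem{Marchand} A. Marchand, {\em Bavard duality for the relative Gromov seminorm}, arXiv preprint, 2023.

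\bibitem{Mineyev} I. Mineyev, {\em Submultiplicativity and the Hanna Neumann conjecture}, Ann. of Math. {\bf 175} (2012), 393--414.

\bibitem{Rado} R. Rado, {\em A theorem on independence relations}, Quart. J. Math. {\bf 13} (1942), 83--89.

\bibitem{RS} E. Rips and Z. Sela, {\em Canonical representatives and equations in hyperbolic groups}, Invent. Math. {\bf 120} (1995), 489--512.

\bibitem{Sela} Z. Sela, {\em Diophantine geometry over groups I, II}, Publ. Math. IH\'ES {\bf 93} (2001), 31--105; Israel J. Math. {\bf 134} (2003), 173--254.

\end{thebibliography}

\end{document}
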